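\documentclass[11pt,reqno]{article}

\usepackage[leqno]{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{times}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\BMM}{\mathit{BMM}}
\newcommand{\TC}{\mathit{TC}}
\newcommand{\Bin}{\mathrm{Bin}}

\begin{document}

\title{Boolean Matrix Multiplication with Limited Storage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\thispagestyle{empty}

\begin{abstract}
\noindent
We study the time $T$ needed to multiply two $n\times n$ Boolean matrices
using $S$ bits of storage, when an algorithm may choose the order and timing
of its outputs according to what it has read.
For such general algorithms the best classical lower bound has been that of
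Abrahamson from 1990, which is trivial once $S\ge n^{3/2}$.
Stronger classical bounds, and the known quantum bounds, assume an output
schedule that is fixed in advance.
\begin{itemize}
\item We prove that randomized branching programs, and therefore RAMs, need
time $T\in\Omega(n^3/\sqrt S)$ for Boolean matrix multiplication.
The standard block algorithm matches this, so the tradeoff for branching
programs is $T^2\cdot S\in\Theta(n^6)$ for all $S$ from order $\log n$ to $n^2$.
\item We prove that fully general quantum algorithms with $S$ qubits need
$T\in\Omega(n^{2.5}/S^{1/4})$ queries for the same problem.
This equals the best bound known for a fixed output schedule.
\item We prove that transitive closure needs $T\in\tilde\Omega(n^4/S)$
classically and $T\in\tilde\Omega(n^3/\sqrt S)$ quantumly.
Both bounds are tight up to polylogarithmic factors when $S$ is at least of
order $n\log n$.
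\end{itemize}
\end{abstract}

\newpage
\setcounter{page}{1}

\section{Introduction}

An algorithm with many outputs and little storage has to write most of its
answers long before it halts.
Time-space tradeoff lower bounds exploit this by showing that a short stretch
of computation can produce only a few correct answers.
Such a bound is much easier to prove if we know in advance which answers each
stretch must produce, because the hard inputs can then be tailored to them.
Algorithms with a fixed schedule of this kind are called
\emph{output-oblivious}.
A RAM is under no such obligation: it can inspect its input, find the answers
that happen to be cheap, and write those first.

For matrix multiplication over a fixed finite field this freedom is known to
be useless.
Abrahamson~\cite{abr91} proved the optimal tradeoff $T\in\Omega(n^3/\sqrt S)$
for branching programs, a model that simulates RAMs with read-only input and
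write-only output.
For the Boolean (AND-OR) product the question has been open since his 1990
paper~\cite{abr90}.
There he analyzed matrices whose entries are independently 1 with probability
$n^{-1/2}$ and obtained
\[
T\in
\begin{cases}
\Omega(n^3/S) & \text{for } S\le n^{1/2},\\
\Omega(n^{2.5}) & \text{for } n^{1/2}\le S\le n,\\
\Omega(n^{3.5}/S) & \text{for } n\le S\le n^{3/2}.
\end{cases}
\]
He also showed that these bounds are optimal for that distribution to within a
logarithmic factor.
They have remained the best worst-case bounds for branching programs, although
the best algorithm known takes time of order $n^3/\sqrt S$.

Klauck, \v{S}palek, and de Wolf~\cite{ksw07} suggested that
$T^2\cdot S\in\Omega(n^6)$ should be the true tradeoff.
Beame, Kornerup, and Whitmeyer~\cite{bkw24} proved this for output-oblivious
algorithms, together with an output-oblivious quantum bound of
$T\in\Omega(n^{2.5}/S^{1/4})$.
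Their proofs embed independent copies of OR in the outputs that a given stretch
of computation produces.
As they point out in recent work~\cite{bkw26}, even direct product theorems
that let the algorithm select its own questions do not suffice to remove the
restriction, because the embedding itself depends on the selected outputs.

Our main result is that $T\in\Omega(n^3/\sqrt S)$ holds for all randomized
branching programs.
This determines their time-space tradeoff for Boolean matrix multiplication up
to a constant factor.
At $S=n^{1/2}$ it raises the lower bound from $n^{2.5}$ to $n^{2.75}$, and at
$S=n^{3/2}$ from the trivial $n^2$ to $n^{2.25}$.
For $S$ up to a small constant times $n^2$, the bound holds even for success
probability $2^{-S}$.

The proof resembles an argument that Beame, Clifford, and
Machmouchi~\cite{bcm12,bcm13} used for frequency moments over sliding windows.
In their problem some outputs are easy to predict, so they charge a program
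only for outputs of one special kind.
They show that on typical inputs a constant fraction of the outputs are of this
kind, and that these outputs retain their uncertainty after conditioning on any
short computation path.
For us the special outputs are the zeros of the product.
The new ingredient is a single restriction of the two matrices under which
\emph{every} set of about $S$ zeros is expensive to establish, whatever its
shape.
Each matrix is half fixed and half random, and the fixed half of each
multiplies the random half of the other.

The same input distribution is hard for quantum computers.
We show that $T\in\Omega(n^{2.5}/S^{1/4})$ for quantum algorithms with no
restriction on their outputs, for which we know of no earlier bound above
$\Omega(n^2)$.
This is optimal up to logarithmic factors at both ends of the range of $S$.
We do not determine whether it is optimal in between, a question that is also
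open for output-oblivious algorithms.

Finally, we apply the method to transitive closure.
With unlimited space this problem is equivalent to Boolean matrix
multiplication~\cite{fm71}, but with limited space it turns out to be
polynomially harder.
It requires $T\in\tilde\Omega(n^4/S)$ classically and
$T\in\tilde\Omega(n^3/\sqrt S)$ quantumly,\footnote{The notation
$\tilde\Omega$ hides factors polylogarithmic in $n$. Logarithms are to base 2.}
and we give nearly matching algorithms when $S$ is at least of order $n\log n$.
The only earlier bounds that we know in these models are the ones inherited
from Boolean matrix multiplication.

\paragraph{Related work}
The method of cutting a branching program into short stages and taking a union
bound over their start nodes is due to Borodin and Cook~\cite{bc82}.
It was applied to matrix problems by Yesha~\cite{yes84} and
Abrahamson~\cite{abr90,abr91}.
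Sparse random inputs, for which a constant fraction of the Boolean product is
zero, come from~\cite{abr90}.

Klauck, \v{S}palek, and de Wolf~\cite{ksw07} proved the output-oblivious bounds
$T\cdot S\in\Omega(n^3)$ classically and $T^2\cdot S\in\Omega(n^5)$ quantumly.
For matrix-vector products they used a fixed sparse matrix whose rows overlap
little, and the fixed halves of our matrices are of the same type.
The coloring argument of~\cite{bkw24} handles some outputs through rows of the
first matrix and others through columns of the second.
Our count in Lemma~\ref{lem:embed} makes a similar division, but only in the
analysis: the restriction is chosen before the outputs are.

Hamoudi and Magniez~\cite{hm23} proved the first time-space tradeoffs for fully
general quantum algorithms, using the recording technique of
Zhandry~\cite{zha19}.
Fully general bounds are now also known for linear algebra over
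fields~\cite{bkw24}, for matrix mapping~\cite{bkw26}, and for sorting and
hashing~\cite{bhk26}.
Our Lemma~\ref{lem:degree} is the recording argument of~\cite{hm23} for biased
bits, written in Fourier language.
Lemma~\ref{lem:qshort} is in the spirit of the selective direct product theorem
for OR in~\cite{bkw26}, with arbitrary overlapping sets in place of disjoint
blocks.
The treatment of the quantum state at the start of a stage is
from~\cite{aar05,ksw07}.

\paragraph{Organization}
The rest of this section defines the problems and the two models.
Section~\ref{sec:classical} proves the lower bound for branching programs and
recalls the algorithm that matches it.
Section~\ref{sec:quantum} extends the argument to quantum algorithms.
Section~\ref{sec:tc} gives the lower and upper bounds for transitive closure.

\paragraph{Boolean Products and Transitive Closure}
The \emph{Boolean product} of 0-1 matrices $A$ and $B$ is the matrix
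$A\bullet B$ with entries $\bigvee_\ell (A_{i\ell}\wedge B_{\ell j})$.
The function $\BMM_n$ maps a pair of $n\times n$ matrices to their Boolean
product.
The function $\TC_n$ takes the adjacency matrix of a directed graph on $n$
vertices and gives, for each ordered pair $(i,j)$, a bit saying whether $j$ is
reachable from $i$.

\paragraph{Branching programs}
A \emph{branching program} is a directed acyclic graph with one source.
Every node other than a sink queries an input bit and has one outgoing edge for
each answer.
An edge may carry any number of \emph{output assignments}, each naming an
output coordinate and a value for it.
An input $x$ determines a path from the source to a sink.
The program is \emph{correct} for $f$ on $x$ if this path assigns every
coordinate at least once and all of its assignments agree with $f(x)$.
The program has \emph{time} $T$ and \emph{space} $S\ge1$ if its paths have
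length at most $T$ and it has at most $2^S$ nodes.
A \emph{randomized} branching program is a distribution over such programs.
A RAM that reads one input entry per step and has $S\ge\log n$ bits of working
storage is simulated with the same time and with space $O(S+\log T)$.

\paragraph{Quantum algorithms}
A \emph{quantum algorithm} with space $S$ acts on at most $S$ qubits, which
include a register that can address every input bit.
A query to $x$ maps the basis state $|u,b,w\rangle$ to
$(-1)^{b\,x_u}|u,b,w\rangle$.
Before, between, and after its $T$ queries the algorithm applies arbitrary
input-independent operations, including measurements.
Each operation may append output assignments, determined by its measurement
outcomes, to a write-only classical tape.
Correctness is defined as above.
This includes the fully general model of~\cite{hm23,bkw24}.

In either model, \emph{bounded error} means that on every input the entire
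output is correct with probability at least $2/3$.
Both $\BMM_n$ and $\TC_n$ need $\Omega(n^2)$ queries for bounded error,
regardless of space.
Indeed, taking $B$ to be the identity, or the graph to have all its edges
directed from one half of the vertices to the other, the output reveals
$\Omega(n^2)$ input bits.
It therefore reveals their parity, which needs $\Omega(n^2)$ queries even
quantumly~\cite{bbcmw01}.
We call this the \emph{trivial bound}.

\section{Boolean Matrix Multiplication on Branching Programs}
\label{sec:classical}

We first prove the lower bound and then check that it is attained.

\subsection{A general sequential lower bound for $\BMM_n$}

\begin{theorem}\label{thm:main}
For $1\le S\le (n/250)^2$ there is a distribution $\mu_{n,S}$ on pairs of
$n\times n$ Boolean matrices with the following property.
Every branching program of time $T$ and space $S$ that is correct for $\BMM_n$
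with probability at least $2^{-S}$ under $\mu_{n,S}$ has
\[
T\ge \frac{n^3}{18000\sqrt S}.
\]
\end{theorem}

Averaging over the random choices of a program, and using the trivial bound
when $S>(n/250)^2$, gives the worst-case statement.

\begin{corollary}\label{cor:main}
Every bounded-error randomized branching program or RAM that computes $\BMM_n$
in time $T$ and space $S$ has $T\in\Omega(n^2+n^3/\sqrt S)$.
\end{corollary}

We would like to show that a stage of about $n\sqrt S$ steps cannot produce
many more than $S$ outputs.
Two obstacles stand in the way.

The first is that ones are cheap.
After reading column $\ell$ of $A$ and row $\ell$ of $B$, a program knows a
whole rectangle of ones of $A\bullet B$.
With space $O(n)$ it can report all the ones, with repetitions, in $2n^2$
steps.
So we will count only the zeros, under a distribution that makes them
plentiful.

The second is that the program chooses which zeros to produce.
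Suppose that $A$ is fixed and $B$ is random.
Outputs in different columns then depend on disjoint sets of variables, but a
program can read one column of $B$ and produce $n$ outputs at once.
If instead $B$ is fixed, it can do the same with a row of $A$.
We will make every output the OR of two terms, one of each type.
A zero then has to be established in both terms, and any set of outputs is
expensive for at least one of them.

The next definition isolates the property that we need.

\begin{definition}
An \emph{OR-system} is a list of subsets $R_1,\ldots,R_M$ of a finite set $V$.
Its outputs on $z\in\{0,1\}^V$ are $y_e(z)=\bigvee_{v\in R_e}z_v$ for
$e\in[M]$.
For $E\subseteq[M]$ let $R(E)=\bigcup_{e\in E}R_e$.
For $D\ge1$, the system is \emph{$(D,m,W)$-expanding} if $|R_e|\le D$ for all
$e$, and $|R(E)|\ge W$ whenever $|E|\ge m$.

A function $f$ \emph{contains} the system if $V$ is a set of input positions of
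$f$ and, for some fixed setting of the other positions, $y_1,\ldots,y_M$ are
$M$ of the output coordinates of $f$.
\end{definition}

Suppose that $f$ contains a $(D,m,W)$-expanding system.
Let $\nu$ be the distribution on inputs of $f$ that uses the fixed setting
outside $V$ and makes the bits in $V$ independently 1 with probability
\[
p=\frac1{4D}.
\]
Let $\mathcal E$ be the event that at least $M/2$ of the outputs $y_e$ are 0.
The \emph{hard distribution} $\mu$ of the system is $\nu$ conditioned on
$\mathcal E$.

\begin{lemma}\label{lem:typical}
$\Pr_\nu[\mathcal E]\ge 1/2$.
\end{lemma}

\begin{proof}
Each $y_e$ is 1 with probability at most $pD=1/4$.
By Markov's inequality, more than $M/2$ of them are 1 with probability at most
$1/2$.
\end{proof}

\paragraph{Correctness of a short computation on its zero outputs}
Call a stretch of computation \emph{productive} on an input if it assigns 0 to
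at least $m$ distinct coordinates among $y_1,\ldots,y_M$, and every one of
these coordinates is indeed 0.

\begin{lemma}\label{lem:short}
A branching program of height at most $W/2$ is productive with probability at
most $e^{-W/(8D)}$ under $\nu$.
\end{lemma}

\begin{proof}
Fix a source-sink path $\pi$ that is followed with positive probability, and
let $E\subseteq[M]$ be the set of coordinates to which it assigns 0.
If $|E|<m$ then $\pi$ is never productive.
Otherwise $|R(E)|\ge W$, so at least $W/2$ variables of $R(E)$ are not queried
on $\pi$.
Conditioned on following $\pi$, these variables are still independently 1 with
probability $p$, and $\pi$ is productive only if all of them are 0.
This has conditional probability at most $(1-p)^{W/2}\le e^{-W/(8D)}$.
Averaging over $\pi$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:tradeoff}
Suppose that $f$ contains a $(D,m,W)$-expanding system of $M\ge4m$ sets, with
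$W\ge160DS$.
Every branching program of time $T$ and space $S$ that is correct for $f$ with
probability at least $2^{-S}$ under $\mu$ has $T\ge MW/(12m)$.
\end{lemma}

\begin{proof}
Let $q=\lfloor W/2\rfloor\ge W/3$, and cut each computation path into at most
$\lceil T/q\rceil$ stages of at most $q$ steps.
Suppose that $\lceil T/q\rceil\le M/(2m)$.
On an input in $\mathcal E$ on which it is correct, the program assigns 0 to at
least $M/2$ of the $y_e$, so one of its stages is productive.

For each of the at most $2^S$ nodes, consider the decision tree obtained by
starting at that node and running for $q$ steps, or until a sink is reached.
Every stage is a run of one of these trees.
By Lemmas~\ref{lem:typical} and~\ref{lem:short}, the program is therefore
correct under $\mu$ with probability at most
\[
2\cdot2^S\cdot e^{-W/(8D)}\le 2^{S+1}e^{-20S}<2^{-S},
\]
a contradiction.
Hence $T/q+1>M/(2m)\ge M/(4m)+1$, which gives $T>qM/(4m)\ge MW/(12m)$.
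\end{proof}

\paragraph{An expanding system inside $\BMM_n$}
The fixed halves of our matrices come from the following standard fact about
random bipartite graphs.
A proof is in Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:sets}
Let $n,N,k$ be positive integers with $N,k\le n$.
There are sets $P_1,\ldots,P_n\subseteq[N]$, each of size at most $4n/k$, such
that for every $I\subseteq[n]$,
\[
\Bigl|\bigcup_{i\in I}P_i\Bigr|\ge\frac N{4k}\min(|I|,k).
\]
\end{lemma}

\begin{lemma}\label{lem:embed}
For $n\ge2$ and every integer $1\le k\le n$, the function $\BMM_n$ contains an
$(8n/k,\ k^2,\ nk/12)$-expanding system of $n^2$ sets.
\end{lemma}

\begin{proof}
Let $N=\lfloor n/2\rfloor\ge n/3$, and let $P$ be the $n\times N$ matrix whose
$i$th row is the indicator vector of the set $P_i$ from Lemma~\ref{lem:sets}.
Let $X$ be an $n\times N$ matrix of variables and $Y$ an $N\times n$ matrix of
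variables.
Set
\[
A=\begin{pmatrix}P&X\end{pmatrix},\qquad
B=\begin{pmatrix}Y\\ P^{\mathsf T}\end{pmatrix},
\]
adding a zero column to $A$ and a zero row to $B$ if $n$ is odd.
Then
\begin{equation}\label{eq:entry}
(A\bullet B)_{ij}=\bigvee_{\ell\in P_i}Y_{\ell j}\ \vee\
\bigvee_{\ell\in P_j}X_{i\ell}.
\end{equation}
Thus the outputs form an OR-system whose sets have size at most $8n/k$.

It is enough to check expansion for a set $E\subseteq[n]\times[n]$ of exactly
$k^2$ outputs.
Let $a_i$ be the number of elements of $E$ in row $i$, and $b_j$ the number in
column $j$.
By~\eqref{eq:entry}, the variables of $R(E)$ in row $i$ of $X$ are indexed by a
union of $a_i$ of the sets $P_1,\ldots,P_n$.
Likewise, those in column $j$ of $Y$ are indexed by a union of $b_j$ of these
sets.
Lemma~\ref{lem:sets} gives
\begin{equation}\label{eq:cover}
|R(E)|\ge\frac N{4k}\Bigl(\sum_i\min(a_i,k)+\sum_j\min(b_j,k)\Bigr).
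\end{equation}
Call row $i$ \emph{heavy} if $a_i>k$.
The first sum in~\eqref{eq:cover} is at least the number of elements of $E$
outside the heavy rows.
There are fewer than $k$ heavy rows, so column $j$ has at most $\min(b_j,k)$
elements of $E$ in heavy rows.
The second sum is therefore at least the number of elements of $E$ inside the
heavy rows.
Together the two sums are at least $k^2$, and $|R(E)|\ge Nk/4\ge nk/12$.
\end{proof}

\paragraph{Assembling the lower bound}
It remains to choose $k$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k=\lceil124\sqrt S\rceil$, so that $k\le125\sqrt S\le n/2$.
Let $\mu_{n,S}$ be the hard distribution of the system in
Lemma~\ref{lem:embed}, whose parameters are
\begin{equation}\label{eq:params}
M=n^2,\qquad D=8n/k,\qquad m=k^2,\qquad W=nk/12.
\end{equation}
We have $M\ge4m$ and $W/D=k^2/96\ge160S$.
Lemma~\ref{lem:tradeoff} now gives
$T\ge n^3/(144k)\ge n^3/(18000\sqrt S)$.
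\end{proof}

\subsection{A matching algorithm for $\BMM_n$}

The upper bound is the familiar block algorithm.
Time here is branching program time, that is, the number of queries.

\begin{theorem}\label{thm:tight}
There is a constant $c$ such that for $c\log n\le S\le n^2$, the least time of
a branching program of space $S$ for $\BMM_n$ is $\Theta(n^3/\sqrt S)$.
This holds for both deterministic and bounded-error programs.
\end{theorem}

\begin{proof}
The lower bound is Corollary~\ref{cor:main}.
For the upper bound let $k=\lfloor\sqrt S/2\rfloor$, and divide the output into
$\lceil n/k\rceil^2$ blocks of at most $k$ rows and $k$ columns.
To compute a block, start from zero and for each $\ell\in[n]$ read the relevant
entries of column $\ell$ of $A$ and row $\ell$ of $B$.
OR their outer product into the block, and output the block at the end.
This needs $k^2+2k+O(\log n)\le S$ bits and at most
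$\lceil n/k\rceil^2\cdot2kn\in O(n^3/\sqrt S)$ queries.
\end{proof}

\section{Boolean Matrix Multiplication on Quantum Computers}
\label{sec:quantum}

We now show that the distribution of Theorem~\ref{thm:main} is also hard for
quantum algorithms.

\begin{theorem}\label{thm:quantum}
Let $1\le S\le(n/250)^2$.
Every quantum algorithm with $T$ queries and space $S$ that is correct for
$\BMM_n$ with probability at least $2^{-S}$ under $\mu_{n,S}$ has
$T\in\Omega(n^{2.5}/S^{1/4})$.
Consequently, for every $S$, bounded-error algorithms have
$T\in\Omega(n^2+n^{2.5}/S^{1/4})$.
\end{theorem}

Only Lemma~\ref{lem:short} needs a substantially new proof, since a quantum
computation has no path on which to condition.
We view its state as a function of the input and expand it in the Fourier basis
for $\nu$.
After $q$ queries, almost all of the weight has degree $O(q\sqrt p)$.
A function of low degree cannot concentrate on the event that a large set of
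variables is all 0, and this holds for every such set.
It therefore does not matter which set the algorithm selects.

Fix a $(D,m,W)$-expanding system contained in $f$, with $p$ and $\nu$ as
before.
Let $H$ be a finite-dimensional Hilbert space with norm $|\cdot|$.
For $g:\{0,1\}^V\to H$ write $\|g\|^2=\E_{z\sim\nu}|g(z)|^2$.
Define
\[
\phi(b)=\frac{b-p}{\sqrt{p(1-p)}},\qquad
\phi_J(z)=\prod_{v\in J}\phi(z_v)\quad\text{for }J\subseteq V.
\]
The $\phi_J$ are orthonormal under $\nu$.
So $g$ has a unique expansion $g=\sum_J\phi_J\,\hat g(J)$ with
$\hat g(J)\in H$, and $\|g\|^2=\sum_J|\hat g(J)|^2$.
Let $\Pi_{<r}$ and $\Pi_{\ge r}$ be the orthogonal projections onto the terms
with $|J|<r$ and $|J|\ge r$.

\paragraph{Short quantum computations have low degree}
Consider an algorithm that starts in an input-independent unit vector of $H$
and alternates queries with input-independent unitaries.
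Let $\psi_t(z)$ be its state after $t$ queries.

\begin{lemma}\label{lem:degree}
For all integers $t,r\ge0$ we have
$\|\Pi_{\ge r}\psi_t\|\le\binom tr(2\sqrt p)^r$.
\end{lemma}

\begin{proof}
Write $\Delta_{t,r}=\|\Pi_{\ge r}\psi_t\|$.
Then $\Delta_{t,0}=1$, and $\Delta_{0,r}=0$ for $r\ge1$.
Input-independent unitaries commute with $\Pi_{\ge r}$, so only the query
operator $O$ can change these quantities.

Split $H$ into orthogonal subspaces according to the contents $(u,b)$ of the
query registers.
If $b=0$ or $u\notin V$, then $O$ acts on the subspace as a constant sign.
Otherwise it multiplies by $1-2z_u$.
For $u\in J$, the function $(1-2z_u)\phi_J$ is a combination of $\phi_J$ and
$\phi_{J\setminus\{u\}}$.
For $u\notin J$,
\[
(1-2z_u)\phi_J=(1-2p)\,\phi_J-2\sqrt{p(1-p)}\;\phi_{J\cup\{u\}}.
\]
On this subspace, then, $\Pi_{\ge r}O\Pi_{<r}$ keeps only the coefficients with
$|J|=r-1$ and $u\notin J$.
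It moves them to the distinct sets $J\cup\{u\}$ and scales them by a factor of
absolute value at most $2\sqrt p$.
Summing squared norms over the subspaces gives
$\|\Pi_{\ge r}O\Pi_{<r}g\|\le2\sqrt p\,\|\Pi_{\ge r-1}g\|$ for all $g$ and
$r\ge1$.
Since $O$ preserves $\|\cdot\|$,
\[
\Delta_{t+1,r}\le\Delta_{t,r}+2\sqrt p\,\Delta_{t,r-1}.
\]
The lemma follows by induction and Pascal's identity.
\end{proof}

\paragraph{Low-degree states cannot find a large set of zeros}
For $Z\subseteq V$ let $\mathbf 1_Z(z)$ indicate that $z_v=0$ for all $v\in Z$.

\begin{lemma}\label{lem:zeros}
If $g=\Pi_{<r}g$, then for every $Z\subseteq V$,
\[
\|\mathbf 1_Z\,g\|^2\le\Pr[\Bin(|Z|,p)<r]\cdot\|g\|^2.
\]
\end{lemma}

\begin{proof}
Let $\mathcal J$ be the family of subsets of $Z$ of size less than $r$.
Write $g=\sum_{J\in\mathcal J}\phi_J\,g_J$, where each $g_J$ depends only on
the variables outside $Z$.
Then $\|g\|^2=\sum_{J\in\mathcal J}\|g_J\|^2$.
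Since $\phi(0)^2=p/(1-p)$, the Cauchy-Schwarz inequality shows that whenever
$\mathbf 1_Z(z)=1$,
\[
|g(z)|^2\le\sum_{J\in\mathcal J}\Bigl(\frac p{1-p}\Bigr)^{|J|}\cdot
\sum_{J\in\mathcal J}|g_J(z)|^2.
\]
The event $\mathbf 1_Z(z)=1$ has probability $(1-p)^{|Z|}$ and is independent
of the variables outside $Z$.
Taking expectations,
\[
\|\mathbf 1_Z\,g\|^2\le
\sum_{J\in\mathcal J}p^{|J|}(1-p)^{|Z|-|J|}\cdot\|g\|^2,
\]
and the sum is the stated binomial probability.
\end{proof}

\begin{lemma}\label{lem:qshort}
A quantum algorithm that starts in an input-independent state, possibly mixed,
and makes $q\le W/(60\sqrt D)$ queries is productive with probability at most
$4e^{-W/(32D)}$ under $\nu$.
\end{lemma}

\begin{proof}
There is no space bound here, so we may purify the initial state and defer all
measurements.
The algorithm then applies a projective measurement $\{\Lambda_\omega\}$ to
$\psi_q(z)$, whose outcome $\omega$ is its list of output assignments.
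Let $E_\omega\subseteq[M]$ be the set of coordinates to which $\omega$ assigns
0, and define
\[
(\Gamma g)(z)=\sum_{\omega:\,|E_\omega|\ge m}
\mathbf 1_{R(E_\omega)}(z)\,\Lambda_\omega\, g(z).
\]
This is an orthogonal projection, and the probability of being productive is
$\|\Gamma\psi_q\|^2$.

Let $\lambda=pW=W/(4D)$ and $r=\lceil\lambda/2\rceil$.
If $|Z|\ge W$, then $\Bin(|Z|,p)$ has mean at least $\lambda$, so the Chernoff
bound gives $\Pr[\Bin(|Z|,p)<r]\le e^{-\lambda/8}$.
Let $g=\Pi_{<r}\psi_q$.
Each $\Lambda_\omega g$ also has degree less than $r$, and each set
$R(E_\omega)$ in the definition of $\Gamma$ has size at least $W$.
By Lemma~\ref{lem:zeros},
\[
\|\Gamma g\|^2=\sum_{\omega:\,|E_\omega|\ge m}
\|\mathbf 1_{R(E_\omega)}\Lambda_\omega g\|^2
\le e^{-\lambda/8}\sum_\omega\|\Lambda_\omega g\|^2\le e^{-\lambda/8}.
\]
For the remaining part of $\psi_q$, note that $2\sqrt p=1/\sqrt D$ and
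$r\ge W/(8D)$.
By Lemma~\ref{lem:degree},
\[
\|\Pi_{\ge r}\psi_q\|\le\Bigl(\frac{eq}{r\sqrt D}\Bigr)^r
\le\Bigl(\frac{8e}{60}\Bigr)^r\le e^{-r}\le e^{-\lambda/2}.
\]
Therefore
$\|\Gamma\psi_q\|\le e^{-\lambda/16}+e^{-\lambda/2}\le2e^{-\lambda/16}$, and
squaring proves the lemma.
\end{proof}

\paragraph{Assembling the quantum lower bound}
We can now prove the counterpart of Lemma~\ref{lem:tradeoff}.

\begin{lemma}\label{lem:qtradeoff}
Suppose that $f$ has at least $M$ input bits and contains a
$(D,m,W)$-expanding system of $M\ge4m$ sets, with $W\ge160DS$.
Every quantum algorithm with $T$ queries and space $S$ that is correct for $f$
with probability at least $2^{-S}$ under $\mu$ has $T\ge MW/(480m\sqrt D)$.
\end{lemma}

\begin{proof}
Let $q=\lfloor W/(60\sqrt D)\rfloor$.
Since $W/(60\sqrt D)\ge1$, we have $q\ge W/(120\sqrt D)$.
Cut the algorithm into $\max(1,\lceil T/q\rceil)$ stages of at most $q$ queries
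each, and suppose that there are at most $M/(2m)$ stages.
As before, on an input in $\mathcal E$, every correct run has a productive
stage.

Fix a stage and an input $z$.
Let $\rho$ be the density matrix of the memory at the start of the stage,
averaged over all earlier measurement outcomes.
The stage is productive with probability $\mathrm{Tr}(F\rho)$ for some positive
semidefinite $F$ that depends on $z$.
Since $\rho\preceq I$, this is at most $\mathrm{Tr}(F)$.
That in turn is at most $2^S$ times the probability that the stage is
productive when started in the maximally mixed state, which does not depend on
the input.
By Lemma~\ref{lem:qshort}, each stage is thus productive under $\nu$ with
probability at most $2^S\cdot4e^{-5S}$.

The memory can address every input bit, so the number of stages is at most
$M\le2^S$.
By Lemma~\ref{lem:typical}, the algorithm is correct under $\mu$ with
probability at most
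\[
2\cdot2^S\cdot2^S\cdot4e^{-5S}=8\,(8/e^5)^S\cdot2^{-S}<2^{-S},
\]
a contradiction.
Hence $\lceil T/q\rceil>M/(2m)$, and so $T>qM/(4m)\ge MW/(480m\sqrt D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quantum}]
Apply Lemma~\ref{lem:qtradeoff} with the parameters~\eqref{eq:params}, where
$k=\lceil124\sqrt S\rceil$.
This gives
\[
T\ge\frac{n^3}{5760\,k}\sqrt{\frac k{8n}}\in\Omega(n^{2.5}/S^{1/4}).
\]
For $S>(n/250)^2$ the bounded-error statement is the trivial bound.
\end{proof}

\paragraph{Lower bounds for matrix-vector products}
Abrahamson~\cite{abr90} conjectured a worst-case tradeoff of
$T\cdot S\in\Omega(n^2)$ for the Boolean product of a fixed matrix with an
input vector.
Klauck, \v{S}palek, and de Wolf~\cite{ksw07} proved this, and a quantum
analogue, for output-oblivious algorithms and a matrix chosen according to $S$.
Our lemmas remove the restriction on the outputs.

\begin{corollary}
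There is a constant $c>0$ such that for $1\le S\le cn$ there is an $n\times n$
matrix $P$ for which computing $x\mapsto P\bullet x$ with bounded error in
space $S$ needs $T\in\Omega(n^2/S)$ on branching programs and
$T\in\Omega(n^{1.5}/\sqrt S)$ quantumly.
\end{corollary}

\begin{proof}
Take the rows of $P$ from Lemma~\ref{lem:sets} with $N=n$ and
$k=\lceil2560S\rceil$, where $c$ is small enough that $k\le n/4$.
They form a $(4n/k,\ k,\ n/4)$-expanding system of $n$ sets, with
$W/D=k/16\ge160S$.
Apply Lemmas~\ref{lem:tradeoff} and~\ref{lem:qtradeoff}.
\end{proof}

\section{Transitive Closure is harder than $\BMM_n$}\label{sec:tc}

In a graph with four layers, one reachability bit can be the OR of a whole
rectangle of variables, where in~\eqref{eq:entry} it was the OR of parts of one
row and one column.
This leads to larger lower bounds.

\subsection{A lower bound for $\TC_n$}

\begin{theorem}\label{thm:tc}
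Every bounded-error branching program of space $S$ for $\TC_n$ has
$T\in\Omega(n^4/(S\log^5n))$.
Every bounded-error quantum algorithm of space $S$ for $\TC_n$ has
$T\in\Omega(n^3/(\sqrt S\log^4n))$.
\end{theorem}

The algorithm may now choose among many shapes for its set of outputs.
We place one copy of the construction in the graph for each aspect ratio, which
is where the logarithmic factors arise.

\begin{lemma}\label{lem:tcembed}
Let $h$ and $K$ be powers of two with $4h\le n$ and $K\le h^2/8$, and let
$L=1+\log h$.
Then $\TC_n$ contains a $(16Lh^2/K,\ 2K,\ h^2/(64L^2))$-expanding system of
$h^2$ sets.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of powers of two between $k_0=\max(1,K/h)$ and
$k_1=\min(h,K)$ inclusive.
It has at most $L$ elements, and for $k\in\mathcal K$ both $k$ and $K/k$ are
integers in $[h]$.
Let $N=\lfloor h/L\rfloor\ge h/(2L)$.

The graph has vertices $s_1,\ldots,s_h$ and $t_1,\ldots,t_h$, and for each
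$k\in\mathcal K$ two further sets $U_k$ and $U'_k$ of $N$ vertices.
These are at most $4h$ vertices in all, and the others are isolated.
For each $k\in\mathcal K$, apply Lemma~\ref{lem:sets} twice, with $h$ in place
of $n$.
With parameter $k$ it gives $P^k_1,\ldots,P^k_h\subseteq U_k$, and with
parameter $K/k$ it gives $Q^k_1,\ldots,Q^k_h\subseteq U'_k$.
We fix edges from $s_i$ to every vertex of $P^k_i$, and from every vertex of
$Q^k_j$ to $t_j$.
The possible edges from $U_k$ to $U'_k$ are the variables, and all other edges
are absent.
Then $t_j$ is reachable from $s_i$ exactly when some variable in
\[
R_{ij}=\bigcup_{k\in\mathcal K}P^k_i\times Q^k_j
\]
is 1, and $|R_{ij}|\le L\cdot(4h/k)(4hk/K)=16Lh^2/K$.

Let $E\subseteq[h]\times[h]$ have at least $2K$ elements.
Rank its rows by their numbers of elements, and let these numbers be
$a_1\ge a_2\ge\cdots\ge a_h$.
Fix $k\in\mathcal K$.
The sets $P^k_i$ of the top $k$ rows cover at least $N/4$ vertices of $U_k$.
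Each such vertex $u$ lies in $P^k_i$ for a row $i$ with at least $a_k$
elements of $E$.
The sets $Q^k_j$ for the columns of those elements cover at least
$(N/4)\min(1,ka_k/K)$ vertices $u'$, and each resulting pair $(u,u')$ is in
$R(E)$.
Different values of $k$ involve disjoint sets of variables, so
\begin{equation}\label{eq:scales}
|R(E)|\ge\frac{N^2}{16}\sum_{k\in\mathcal K}\min(1,ka_k/K).
\end{equation}

Since $N^2/16\ge h^2/(64L^2)$, it remains to show that the sum
in~\eqref{eq:scales} is at least 1.
We may assume that $ka_k<K$ for all $k\in\mathcal K$.
Then no row of rank greater than $k_1$ meets $E$, because either $k_1=h$, or
$k_1=K$ and $a_K=0$.
The rows of rank less than $k_0$ hold at most $(k_0-1)h<K$ elements.
For $k\in\mathcal K$, the rows of rank $k$ through $2k-1$ hold at most $ka_k$
elements.
Hence $\sum_{k\in\mathcal K}ka_k\ge|E|-K\ge K$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tc}]
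Let $h$ be the largest power of two with $4h\le n$, let $L=1+\log h$, and let
$K$ be the least power of two that is at least $2^{18}L^3S$.
If $K>h^2/8$ then $S\in\Omega(n^2/\log^3n)$, and both claims follow from the
trivial bound.
Otherwise Lemma~\ref{lem:tcembed} gives a system with $M=h^2\ge4m$ and
$W/D=K/(1024L^3)\ge160S$.
Here
\[
\frac{MW}m=\frac{h^4}{128L^2K}\in\Omega\Bigl(\frac{n^4}{L^5S}\Bigr)
\qquad\text{and}\qquad
\sqrt D=4h\sqrt{L/K}\in O\Bigl(\frac n{L\sqrt S}\Bigr).
\]
Lemmas~\ref{lem:tradeoff} and~\ref{lem:qtradeoff} give the two bounds.
\end{proof}

The graphs above have four layers, and their reachability bits are the entries
of a product of three matrices.
If edge directions are ignored, $s_i$ and $t_j$ are at distance 3 exactly when
the corresponding bit is 1.
Both bounds therefore hold as well for the Boolean product of three matrices,
and for all-pairs distances in unweighted undirected graphs.

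\subsection{Time-space efficient algorithms for $\TC_n$}

Standard techniques come close to both lower bounds once there is room for a
graph search.
As in Theorem~\ref{thm:tight}, we count queries.

\begin{theorem}
There is a constant $c$ such that for $cn\log n\le S\le n^2$, the function
$\TC_n$ can be computed in space $S$ by a deterministic branching program with
$T\in O(n^4/S)$, and by a bounded-error quantum algorithm with
$T\in O(n^3\log n/\sqrt S)$.
\end{theorem}

\begin{proof}
First find the strongly connected components and a topological order on them by
depth-first search~\cite{tar72}.
This takes $O(n^2)$ queries and $O(n\log n)$ bits.
Then divide the vertices into batches of $s=\lfloor S/(2n)\rfloor$ sources, the
last batch possibly being smaller.

For one batch, give each component an $s$-bit label recording the sources that
reach it.
Initially a label contains just the sources inside the component.
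Process the components in topological order.
For each vertex $v$ of the current component and each edge $(u,v)$ from an
earlier component, merge the label of the component of $u$ into the current
label.
At the end the labels give all outputs for the batch.
They occupy at most $S/2$ bits, and a batch takes at most $n^2$ queries, for a
total of $O(n^3/s)=O(n^4/S)$.

The quantum algorithm differs only in how it scans the vertices $u$ for a given
$v$.
Call $u$ \emph{useful} if it is in an earlier component, $(u,v)$ is an edge,
and merging would enlarge the current label.
A vertex that is not useful cannot become useful later, so it is enough to jump
repeatedly to the next useful vertex.
Grover search~\cite{gro96,bbht98} decides whether an interval of length $g$
contains a useful vertex using $O(\sqrt g\log n)$ queries and $O(\log n)$ extra
qubits, with error any desired inverse polynomial in $n$.
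By doubling and then bisecting, a jump of length $g$, or a final jump of length
$g$ past the end of the list, also costs $O(\sqrt g\log n)$ queries.

The label grows at most $s$ times, so there are at most $s+1$ jumps, of total
length at most $n+1$.
By the Cauchy-Schwarz inequality they cost $O(\sqrt{sn}\log n)$ queries
together.
Summing over the $n$ choices of $v$ and the $\lceil n/s\rceil$ batches gives
$O(n^{2.5}\log n/\sqrt s)=O(n^3\log n/\sqrt S)$.
There are only polynomially many searches, so with probability at least $2/3$
none of them errs.
We halt the algorithm if it exceeds the stated number of queries, which can
happen only after an error.
\end{proof}

\appendix
\newpage

\section{Proof of Lemma~\ref{lem:sets}}\label{sec:appendix}

Let $\beta=n/k\ge1$ and $d=\lfloor4\beta\rfloor\ge3\beta$.
Independently for each $i$, let $P_i$ be the set of values taken by $d$
independent uniform samples from $[N]$.
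Then $|P_i|\le4n/k$.
By monotonicity it is enough to obtain the stated bound for sets $I$ of size at
most $k$.

Fix $1\le t\le k$, and let $\alpha=t/(4k)\le1/4$ and
$u=\lfloor\alpha N\rfloor$.
If some $t$ of the sets have a union of size less than $\alpha N$, then all
$td$ of their samples lie in one set of size $u$.
This is impossible when $u=0$.
Otherwise it has probability at most
\[
\binom nt\binom Nu\Bigl(\frac uN\Bigr)^{td}.
\]
The last factor is at most $\alpha^{td}$.
For the first we have
\[
\binom nt\le\Bigl(\frac{en}t\Bigr)^t=\Bigl(\frac{e\beta}{4\alpha}\Bigr)^t
\le\Bigl(\frac\beta\alpha\Bigr)^t.
\]
For the second, note that $(eN/u)^u$ is increasing in $u$ on $(0,N]$, that
$e\le1/\alpha$, and that $\alpha N\le t\beta/4$.
Hence
\[
\binom Nu\le\Bigl(\frac{eN}u\Bigr)^u\le\Bigl(\frac e\alpha\Bigr)^{\alpha N}
\le\alpha^{-2\alpha N}\le\alpha^{-t\beta/2}.
\]
Since $d-1-\beta/2\ge3\beta/2$, the probability of failure for this $t$ is at
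most
\[
\bigl(\beta\,\alpha^{d-1-\beta/2}\bigr)^t\le\bigl(\beta\,8^{-\beta}\bigr)^t
\le8^{-t}.
\]
The sum of these bounds over all $t\ge1$ is less than 1, so some choice of
$P_1,\ldots,P_n$ works for every $I$. \qed

\end{document}
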